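\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathptmx}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\H}{\mathrm{H}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\LM}{\operatorname{LM}}
\newcommand{\M}{\operatorname{M}}
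\newcommand{\id}{\operatorname{id}}

\title{\bf Smooth lines in the projective plane\\ and involutions of homotopy spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}\noindent
The symplectic spheres of degree one in $\CP^2$ form a space with the weak homotopy type of the dual plane. We show that the smooth spheres of degree one do not. The fundamental group of the component of the complex lines maps onto~$\Z/2$, and the whole space has infinite-dimensional mod~2 cohomology. We also find an exotic diffeomorphism of the 4-sphere which becomes isotopic to the identity after a single blow-up. The proofs compare the equivariant Bauer--Furuta invariants of involutions that have a common blow-up.
\end{abstract}

\section*{Introduction}

Let $\cL$ be the space of smoothly embedded oriented 2-spheres in $\CP^2$ which represent the homology class of a complex line. We call its points \emph{smooth lines}. The complex lines form a copy of the dual projective plane in~$\cL$, and it follows from Gromov's work~\cite{Gromov} that this is weakly equivalent to the space of symplectic lines. The problem addressed here is whether such rigidity persists without the symplectic condition. Is the inclusion of the dual plane a weak equivalence onto~$\cL$, or at least onto the component~$\cL_0$ which contains it? We show that both answers are negative.

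Earlier work on $\cL$ concerns its set of components. Melvin~\cite{Melvin} related smooth lines to Gluck twists, see also~\cite[Problem~4.23]{Kirby}, and Hughes, Kim and Miller~\cite{HKM:Isotopies} isotoped many of them to complex lines. Auckly and Ruberman~\cite{AucklyRuberman} have constructed exotic families of embedded spheres, but in manifolds with larger second Betti number. We know of no earlier result which distinguishes $\cL_0$ from the dual plane.

The fundamental group of $\cL_0$ is tied to the question of which diffeomorphisms of the 4-ball become isotopic to the identity in~$\CP^2$. Kang, Park and Taniguchi~\cite{KPT} recently detected an exotic diffeomorphism of $S^4$ by means of a $\Z/2$-valued invariant due to Lin and Mukherjee~\cite{LinMukherjee}. They ask whether $\CP^2$ has exotic diffeomorphisms, and how many stabilisations their example survives. Their computation, and Miyazawa's computation~\cite{Miyazawa} of the real Seiberg--Witten degrees of certain 2-knots, are the two non-vanishing results that we take from the literature.

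Section~1 recalls these invariants and shows that the Lin--Mukherjee invariant vanishes on involutions with isolated fixed points. In Section~2, a Gluck twist turns the involution from~\cite{KPT} into one of that kind. The two involutions are compared in Section~3. By Theorem~\ref{thm:dies}, their quotient is an exotic diffeomorphism which becomes isotopic to the identity in every closed oriented 4-manifold whose universal cover is not spin. Theorem~\ref{thm:loop} deduces that $\pi_1(\cL_0)$ maps onto~$\Z/2$.

Sections~4 and~5 are independent of these results, apart from the set-up. There we find a sequence of smooth lines that are invariant under one linear involution of~$\CP^2$ and whose blow-downs have Miyazawa degrees~$3,9,27,\dots$ The squares of these numbers are the values, at fixed points, of a single class in Borel equivariant K-theory. This leads to Theorem~\ref{thm:infinite}: the vector space $\H^*(\cL;\F_2)$ is infinite-dimensional, so that $\cL$ is not weakly equivalent to any finite complex. We do not decide whether $\cL$ is connected, nor do we settle the two questions from~\cite{KPT} as they are posed. What our results say about the latter is explained in Section~\ref{sec:consequences}.

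All manifolds are smooth and oriented. Diffeomorphisms and codimension zero embeddings preserve orientations unless stated otherwise, and spaces of maps carry the $C^\infty$-topology. The group $\Diff_\partial(D^4)$ consists of the diffeomorphisms which are the identity near the boundary. We write $\TT$ for the circle group and $\Z_2$ for the 2-adic integers. The 2-sphere is identified with~$\C\cup\{\infty\}$, and $\gamma(w,z)=(zw,z)$ is the Gluck map of~$S^2\times S^1$.

\section{Involutions and their invariants}

This section collects what we need about the monopole map of a homotopy 4-sphere, and proves a vanishing result.

\subsection{The monopole map}\label{sec:monopole}

Let $\Sigma$ be a homotopy 4-sphere with a Riemannian metric, and let $W^\pm$ be the spinor bundles of its spin structure. In Coulomb gauge, the monopole map is
\begin{align*}
\mu\colon\Ker(\d^*)\oplus\Gamma(W^+)&\longrightarrow\Omega^+\oplus\Gamma(W^-)\\
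(a,\psi)&\longmapsto(\d^+a-q(\psi),\,D\psi+a\cdot\psi),
\end{align*}
where the forms are imaginary and $q$ is quadratic. The operator $\d^+$ is an isomorphism on~$\Ker(\d^*)$, and the Dirac operator $D$ has index zero. The map is equivariant for~$\Pin(2)=\TT\cup j\TT$. This group acts on spinors through their quaternionic structure, and on forms through the sign character of~$\Pin(2)/\TT$.

Let $\tau$ be a non-trivial involution of~$\Sigma$. By Smith theory, its fixed set consists of two points or is a 2-sphere. Choose an invariant metric and a lift $\tilde\tau$ to the spin structure. Inspection at a fixed point gives $\tilde\tau^2=1$ in the first case and $\tilde\tau^2=-1$ in the second. The lift commutes with~$\Pin(2)$, and $\mu$ is equivariant for the group $G$ that they generate. Finite-dimensional approximation~\cite{BauerFuruta} yields a pointed $G$-map
\begin{equation}\label{eq:f}
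f\colon S^U\longrightarrow S^V
\end{equation}
between representation spheres. See~\cite[Section~2]{Szymik:Galois} for equivariant Bauer--Furuta invariants in general, and~\cite{Bryan} for the spin case.

There are splittings $U=U_0\oplus U_1$ and $V=V_0\oplus V_1$ into forms and spinors. The operator $\d^+$ is an isomorphism from $U_0$ to~$V_0$, and the restriction of $f$ to $S^{U_0}$ is $G$-homotopic to its compactification. The difference $[U_1]-[V_1]$ is the $G$-index of~$D$.

\subsection{Two numerical invariants}\label{sec:invariants}

Suppose first that the fixed set of $\tau$ is a sphere. Then $I=j\tilde\tau$ is an involution. It is complex anti-linear on spinors, so that its two eigenspaces in~$U_1$ have equal dimensions, and likewise in~$V_1$. Hence $U$ and $V$ are isomorphic representations of~$\langle I\rangle$. The \emph{Miyazawa degree}~\cite{Miyazawa} is the number
\[
\M(\tau)=|\deg(f^I)|,
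\]
where $f^I$ is the map between the $I$-fixed spheres. The definition applies to $\F_2$-homology spheres as well. For a 2-knot $F$ in~$S^4$, we write $\M(F)$ for the degree of the deck involution of the double cover branched along~$F$.

Now let $h$ be any diffeomorphism of~$\Sigma$. A lift to the spin structure makes its mapping torus into a spin family over the circle. The family Bauer--Furuta invariant~\cite{Szymik:Families} is a fibrewise $\Pin(2)$-map between the compactifications of two vector bundles. These bundles are identified by means of $\d^+$ on forms, and by means of a quaternionic isomorphism on spinors. The latter is unique up to homotopy, because the groups $\operatorname{Sp}(n)$ are simply connected. The reduced part of the resulting stable class lies in a subgroup of order two of~$\pi_1^{\Pin(2)}(S^0)$, and it is the \emph{Lin--Mukherjee invariant}~$\LM(h)$. In particular, $\LM(h)$ is zero if the fibrewise map is homotopic to the identity. See~\cite{LinMukherjee} and~\cite[Section~2]{KPT}.

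For $A$ in $\SL_3(\Z)$, let $X_A$ be the mapping torus of $A$ on the 3-torus. Surgery on the zero section, with either of its two framings, gives a manifold whose fundamental group is the cokernel of~$A-1$. If $\det(A-1)=\pm1$, these are the two \emph{Cappell--Shaneson spheres} of~$A$, see~\cite{CappellShaneson}. They differ by the Gluck twist along the belt sphere.

\begin{thm}[Kang--Park--Taniguchi~\cite{KPT}]\label{thm:KPT}
The invariant $\LM$ is a homomorphism $\pi_0\Diff(\Sigma)\to\Z/2$ which does not depend on the spin lifts. There is a matrix $B$ in $\SL_3(\Z)$ with the following property. One of its Cappell--Shaneson spheres is~$S^4$, the double cover branched along the belt sphere is a Cappell--Shaneson sphere of~$B^2$, and the deck involution $\tau_0$ satisfies~$\LM(\tau_0)=1$.
\end{thm}

\subsection{Isolated fixed points}

The non-vanishing in the preceding theorem comes from solutions that are fixed by~$I$. For the other type of involution there is no such element in~$G$, and a dimension count applies.

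\begin{prop}\label{prop:isolated}
If an involution $\tau$ of a homotopy 4-sphere has exactly two fixed points, then $\LM(\tau)=0$.
\end{prop}

\begin{proof}
Here $G=\Pin(2)\times\Z/2$. The representations $U_1$ and $V_1$ are sums of copies of $\HH_+$ and~$\HH_-$, on which $\tilde\tau$ acts by $+1$ and~$-1$, respectively. As $D$ has index zero, its $G$-index is $k([\HH_+]-[\HH_-])$ for some integer~$k$. The complex trace of $\tilde\tau$ on the index is then~$4k$. In the Atiyah--Bott formula~\cite{AtiyahBott}, each of the two fixed points contributes~$\pm1/4$ to this trace. Therefore~$k=0$, and we may choose a $G$-isomorphism $\lambda\colon U\to V$ which is $\d^+$ on~$U_0$.

We claim that the map~\eqref{eq:f} is $G$-homotopic to the compactification of~$\lambda$. There is such a homotopy on~$S^{U_0}$, and $S^U$ is obtained from $S^{U_0}$ by attaching cells of the form~$G/H\times D^n$. The group $\Pin(2)$ acts freely outside of~$S^{U_0}$, and its only element of order two is~$-1$. So each group $H$ which occurs is trivial or generated by~$\pm\tilde\tau$. In particular, it is finite and central. The interior of the cell is then a subset of $U^H$ of dimension~$n+1$, which gives
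\[
n<\dim U^H=\dim V^H.
\]
The obstruction to extending the homotopy over the cell lies in~$\pi_n(S^{V^H})$, and this vanishes. The claim follows by induction on the cells.

Give the mapping torus of $\tau$ the constant fibrewise metric. Its family invariant is represented by the mapping torus of~$f$, glued by means of~$\tilde\tau$. By the claim, this is fibrewise $\Pin(2)$-homotopic to the bundle isomorphism induced by~$\lambda$. That isomorphism may be used as the identification in Section~\ref{sec:invariants}, and then the family invariant is the identity.
\end{proof}

\section{Gluck twists}

In this section, $\tau_0$ is an involution of a homotopy 4-sphere $\Sigma_0$ whose fixed set is a 2-sphere, and $\Sigma_1$ is the Gluck twist along that sphere. We transport the involution to $\Sigma_1$ and prepare the comparison of the two mapping classes.

\subsection{Twisting along the fixed sphere}

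Choose a tubular neighbourhood $S^2\times\{|z|<5\}$ in which $\tau_0(w,z)=(w,-z)$. The manifold $\Sigma_1$ is obtained by removing $S^2\times\{0\}$ and gluing in a copy of $S^2\times\{|z|<1\}$, with coordinates~$(w',z)$, by means of
\[
w=\frac{z}{|z|}\,w'.
\]
Let $E$ be the complement of $S^2\times\{|z|<2\}$ in~$\Sigma_0$, and write $\Sigma_i=E\cup N_i$, where $N_i$ is the closure of the complement of~$E$. Both $N_0$ and $N_1$ contain the collar~$C=S^2\times\{1\leqslant|z|\leqslant2\}$.

\begin{prop}\label{prop:twist}
There is an involution $\tau_1$ of $\Sigma_1$ with exactly two fixed points, and there is a diffeomorphism $g$ of~$E$, equal to the identity near the boundary, such that for $i=0,1$ the extension $g_i$ of $g$ by the identity of $N_i$ is isotopic to~$\tau_i$.
\end{prop}

\begin{proof}
In the new coordinates, $\tau_0$ is given by $(w',z)\mapsto(-w',-z)$. This extends smoothly over~$z=0$ and defines~$\tau_1$. Its fixed points are $(0,0)$ and~$(\infty,0)$.

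Let $\chi$ be a smooth function which is $1$ on $[0,3]$ and $0$ on~$[4,5)$. The formula
\[
R_t(w,z)=(w,e^{\pi it\chi(|z|)}z)
\]
defines an isotopy of $\Sigma_0$ which starts at the identity. In the new coordinates it reads $(w',z)\mapsto(e^{-\pi it}w',e^{\pi it}z)$, so that it defines an isotopy of $\Sigma_1$ as well. In both manifolds, $R_1\tau_i$ is the identity where~$|z|\leqslant3$, and the two maps agree on~$E$. Let $g$ be their common restriction.
\end{proof}

\subsection{Absorbing the twist}

Fix a ball in the interior of~$C$, and use it to form all connected sums with $N_i$ or~$\Sigma_i$. The following is a relative form of a well-known principle. It goes back to Melvin~\cite{Melvin} for the projective plane; see also~\cite{AkbulutYasui}.

\begin{prop}\label{prop:absorb}
Let $X$ be a closed connected 4-manifold whose universal cover is not spin. There is a diffeomorphism $N_0\#X\to N_1\#X$ which is the identity near the boundary.
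\end{prop}

\begin{proof}
Let $N$ be the union of $C$ and $D^3\times S^1$ along~$S^2\times\{|z|=1\}$. Let $e_0$ be the inclusion of $D^3\times S^1$ into~$N\#X$, and put $e_1(v,z)=e_0(\rho_zv,z)$. Here $\rho_z$ in $\SO(3)$ is the rotation which acts on $S^2$ as multiplication by~$z$. Surgery along $e_i$ produces~$N_i\#X$. By isotopy extension, it suffices to show that $e_0$ and $e_1$ are isotopic in the interior of~$N\#X$.

The two framed core circles define loops in the oriented frame bundle~$\operatorname{Fr}$ of~$N\#X$. They differ by the generator of~$\pi_1\SO(4)$. In the exact sequence
\[
\pi_2(N\#X)\longrightarrow\pi_1\SO(4)\longrightarrow\pi_1(\operatorname{Fr}),
\]
the first map is the evaluation of~$w_2$, and it is onto by the hypothesis on~$X$. So the loops are homotopic. By the Smale--Hirsch theorem, the framed circles are regularly homotopic, and a generic regular homotopy of a circle in a 4-manifold is an isotopy. Uniqueness of tubular neighbourhoods finishes the proof.
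\end{proof}

\subsection{The Cappell--Shaneson example}

We shall use the following result of Gompf~\cite[Section~3]{Gompf}, which builds on~\cite{Akbulut} and is extended in~\cite{KimYamada}. If $A$ in $\SL_3(\Z)$ has $\det(A-1)=1$, and its trace is between $-6$ and~$9$, then both Cappell--Shaneson spheres of $A$ are diffeomorphic to~$S^4$.

\begin{prop}\label{prop:standard}
For the involution $\tau_0$ of Theorem~\ref{thm:KPT}, both $\Sigma_0$ and $\Sigma_1$ are diffeomorphic to~$S^4$.
\end{prop}

\begin{proof}
The fixed sphere of $\tau_0$ is the belt sphere of the surgery on~$X_{B^2}$. Thus $\Sigma_0$ and $\Sigma_1$ are the two Cappell--Shaneson spheres of~$B^2$. Both $B-1$ and $B^2-1$ are invertible over~$\Z$, and hence so is~$B+1$. If $t^3-at^2+bt-1$ is the characteristic polynomial of~$B$, this says that
\[
|a-b|=1\qquad\text{and}\qquad|a+b+2|=1.
\]
So $(a,b)$ is one of $(0,-1)$, $(-1,0)$, $(-1,-2)$ and~$(-2,-1)$. The traces of $B^2$ and $B^{-2}$ are $a^2-2b$ and~$b^2-2a$, and they lie in~$\{1,2,5,6\}$. These two matrices have the same Cappell--Shaneson spheres, and one of them satisfies~$\det(A-1)=1$. Gompf's result applies to it.
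\end{proof}

\section{The fundamental group}

For a closed connected 4-manifold~$X$, extension by the identity along an embedding of $D^4$ gives a homomorphism
\[
\iota_X\colon\pi_0\Diff_\partial(D^4)\longrightarrow\pi_0\Diff(X).
\]
By the disc theorem, it does not depend on the embedding. Consequently, conjugation by any diffeomorphism $X\to Y$ carries $\iota_X$ to~$\iota_Y$. We abbreviate $\LM(\iota_{S^4}(u))$ to~$\LM(u)$. In this section, we find an element in the kernel of $\iota_{\CP^2}$ and convert it into a loop of smooth lines.

\subsection{A diffeomorphism that does not survive a blow-up}

\begin{thm}\label{thm:dies}
There is a class $u$ in $\pi_0\Diff_\partial(D^4)$ with $\LM(u)=1$ such that $\iota_X(u)$ is trivial for every closed connected oriented 4-manifold $X$ whose universal cover is not spin.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:twist} to the involution of Theorem~\ref{thm:KPT}. By Proposition~\ref{prop:standard} and the disc theorem, the complement in $\Sigma_i$ of the open ball chosen in $C$ is diffeomorphic to~$D^4$. Fix such diffeomorphisms. Since $g_i$ is the identity near the ball, it defines a class $u_i$ in~$\pi_0\Diff_\partial(D^4)$. Theorem~\ref{thm:KPT} and Proposition~\ref{prop:isolated} give
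\[
\LM(u_0)=\LM(\tau_0)=1\qquad\text{and}\qquad\LM(u_1)=\LM(\tau_1)=0.
\]
Hence $u=u_1^{-1}u_0$ has $\LM(u)=1$.

Let $X$ be as in the statement. Proposition~\ref{prop:absorb} provides a diffeomorphism $h\colon\Sigma_0\#X\to\Sigma_1\#X$ which is the identity on~$E$. The map $g_i\#\id_X$ is $g$ on~$E$ and the identity elsewhere, so that
\[
h\circ(g_0\#\id_X)\circ h^{-1}=g_1\#\id_X.
\]
With $Y=\Sigma_1\#X$, the left hand side represents $\iota_Y(u_0)$ and the right hand side represents~$\iota_Y(u_1)$. Thus $\iota_Y(u)$ is trivial, and $Y$ is diffeomorphic to~$X$.
\end{proof}

\subsection{Consequences for diffeomorphisms}\label{sec:consequences}

By the Alexander trick, $\iota_{S^4}(u)$ is topologically isotopic to the identity. It is therefore an exotic diffeomorphism of $S^4$ which is killed by one blow-up of either sign, and also by one stabilisation with~$\CP^2\#\overline{\CP^2}$. The next statement restricts the methods which can detect exotic diffeomorphisms of the projective plane.

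\begin{cor}
If the universal cover of $X$ is not spin, there is no function on $\pi_0\Diff(X)$ whose composition with $\iota_X$ is~$\LM$.
\end{cor}

The stabilisation question in~\cite{KPT} concerns $\tau_0$ itself. For this class, the proof shows only that it agrees, after one blow-up, with the class of~$\tau_1$, on which $\LM$ vanishes. We do not know whether $\tau_1$ is isotopic to the identity, and our argument does not cover stabilisation with~$S^2\times S^2$.

\subsection{Parametrised lines}\label{sec:parametrised}

Write $\CP^2=\C^2\cup\ell$, with $\ell$ the line at infinity. The complement $\nu$ of the open unit ball is a closed tubular neighbourhood of~$\ell$. The group $\U(2)$ acts on $\CP^2$ and preserves both $\nu$ and~$\ell$. Let $\cP$ be the space of embeddings $\varphi\colon\nu\to\CP^2$ for which $\varphi(\ell)$ lies in~$\cL$.

By isotopy extension, $\varphi\mapsto\varphi(\ell)$ is a fibration. Every smooth line has normal Euler number one, so that it is surjective. Uniqueness of tubular neighbourhoods identifies its fibre, up to homotopy, with the group of oriented automorphisms of the normal bundle of $\ell$ which cover a diffeomorphism of~$\ell$. That group is an extension of $\Diff(S^2)\simeq\SO(3)$ by a gauge group which is equivalent to~$\TT$. It follows that the inclusion of $\U(2)$ is a weak equivalence. There is thus a fibration sequence
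\begin{equation}\label{eq:fibration}
\U(2)\longrightarrow\cP\longrightarrow\cL,
\end{equation}
in which the first map restricts the action of $\U(2)$ to~$\nu$.

\subsection{Loops of lines}

\begin{thm}\label{thm:loop}
The fundamental group of $\cL_0$ maps onto the kernel of~$\iota_{\CP^2}$, and hence onto~$\Z/2$. In particular, the inclusion of the space of complex lines into $\cL_0$ is not a weak equivalence.
\end{thm}

\begin{proof}
Restriction to $\nu$ is a fibration from the group of homologically trivial diffeomorphisms of $\CP^2$ to~$\cP$. Its fibre over the inclusion is equivalent to~$\Diff_\partial(D^4)$. This gives an exact sequence of groups
\[
\pi_1(\cP)\stackrel{\partial}{\longrightarrow}\pi_0\Diff_\partial(D^4)\xrightarrow{\iota_{\CP^2}}\pi_0\Diff(\CP^2).
\]
By~\eqref{eq:fibration}, the group $\pi_1(\cL_0)$ is the quotient of $\pi_1(\cP)$ by the image of~$\pi_1\U(2)$. Loops in $\U(2)$ extend to loops of diffeomorphisms of~$\CP^2$, so that $\partial$ is trivial on them. Therefore $\partial$ induces a surjection from $\pi_1(\cL_0)$ onto the kernel of~$\iota_{\CP^2}$. By Theorem~\ref{thm:dies}, the homomorphism $\LM$ is non-trivial on this kernel. The last statement holds because the dual plane is simply connected.
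\end{proof}

\section{Invariant lines}

From now on, $r$ is the element $\operatorname{diag}(-1,1)$ of~$\U(2)$. It acts on $\CP^2$ and on~$S^4=\C^2\cup\{\infty\}$, and
\[
\kappa(\varphi)=r\circ\varphi\circ r
\]
defines an involution of~$\cP$. The aim of this section is to produce infinitely many fixed points of $\kappa$ that can be told apart.

\subsection{Blowing down}

Use $y=x/|x|^2$ as a chart of $S^4$ at infinity. This chart is $\U(2)$-equivariant. It identifies $\nu$, with the orientation reversed, with the complex blow-up of the ball $|y|\leqslant1$ at the origin.

For $\varphi$ in~$\cP$, let $\Sigma_\varphi$ be the one-point compactification of~$\CP^2\setminus\varphi(\ell)$, with $y\circ\varphi^{-1}$ as a chart at the added point. Since $\Sigma_\varphi\#\CP^2$ is diffeomorphic to~$\CP^2$, this is a homotopy sphere. By isotopy extension, the $\Sigma_\varphi$ are the fibres of a bundle $Z\to\cP$ of smooth manifolds, and the charts provide it with a framed section.

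The action of $r$ on $\CP^2$ induces diffeomorphisms~$\Sigma_\varphi\to\Sigma_{\kappa(\varphi)}$. Together they form an involution of $Z$ which covers~$\kappa$ and is given by the linear map $r$ in the charts. If $\varphi$ is fixed by~$\kappa$, we obtain an involution $\tau_\varphi$ of $\Sigma_\varphi$ whose fixed set is a 2-sphere.

\subsection{Twist-roll spun knots}

Let $k$ be a knotted arc in $D^3$ which follows the vertical axis near the boundary, and let $g$ be a diffeomorphism of the pair $(D^3,k)$ which is the identity near~$\partial D^3$. The union of the mapping torus of $g$ with $(S^2,\{0,\infty\})\times D^2$ is a 2-knot in~$S^4$, see~\cite{Litherland}. The \emph{twist} is the diffeomorphism which is supported in a collar of $\partial D^3$ and performs one full rotation about the axis across it. Regluing $S^2\times D^2$ by $\gamma$ has the effect of composing $g$ with the twist or its inverse.

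Let $F_{m,n}$ be the 2-knot obtained from the pretzel knot $P(-2,3,7)$ with $m$ twists and $n$ rolls in the sense of~\cite{Litherland}. We need two known facts.

\begin{enumerate}
\item[(a)] For one of $m=\pm18$, depending on conventions, $F_{m,1}$ is unknotted~\cite{Teragaito}. Indeed, 18-surgery on $P(-2,3,7)$ is a lens space~\cite{FintushelStern}, so that Litherland's fibration theorem exhibits a 3-ball as a fibre.
\item[(b)] The Miyazawa degree is multiplicative under connected sums of 2-knots, and $\M(F_{m,n})=3$ whenever $m+2n\equiv2$ mod~$4$, see~\cite{Miyazawa}.
\end{enumerate}

Reflecting the spinning circle shows that the mirror image of $F_{m,n}$ is~$F_{-m,-n}$. Hence (b) holds for both orientations of~$S^4$. The use of (a) to relate Miyazawa's examples to the standard sphere is due to Hughes, Kim and Miller~\cite{HKM:Covers}.

\begin{prop}\label{prop:knots}
For each $n\geqslant1$ there is an $r$-invariant 2-sphere in $S^4$ with a tubular neighbourhood $S^2\times D^2$ on which $r(w,z)=(-w,z)$, such that the following holds. Regluing this neighbourhood by $\gamma$ gives an involution of Miyazawa degree~$3^n$, for either orientation.
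\end{prop}

\begin{proof}
Let $m$ be as in~(a). Choose $n$ disjoint small balls in $D^3$ with centres on the axis. Let $k$ follow the axis outside of them, and be knotted as $P(-2,3,7)$ inside of each. Let $g$ consist of $m$ twists and one roll in every small ball. The resulting 2-knot is the connected sum of $n$ copies of~$F_{m,1}$, and so it is unknotted. Its double branched cover can therefore be identified with~$(S^4,r)$.

The pre-image of the piece $(S^2,\{0,\infty\})\times D^2$ is a copy of~$S^2\times D^2$, on which the covering map is $(w,z)\mapsto(w^2,z)$ and $r$ acts as stated. The map $\gamma$ commutes with $r$ and covers~$\gamma^2$. Regluing by $\gamma$ thus gives the deck involution of the 2-knot which is obtained by composing $g$ with two twists of~$D^3$, or with their inverses.

The complement of the small balls in $(D^3,k)$ is invariant under rotations about the axis. So the twist of $D^3$ is isotopic, as a diffeomorphism of the pair and relative to the boundary, to the product of the twists of the small balls. The new 2-knot is therefore the connected sum of $n$ copies of~$F_{m\pm2,1}$. Since $m\pm2$ is divisible by~$4$, its degree is $3^n$ by~(b).
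\end{proof}

\subsection{Lines of large Miyazawa degree}

The passage from 2-knots to smooth lines is Melvin's construction~\cite{Melvin}, carried out equivariantly.

\begin{prop}\label{prop:lines}
For each $n\geqslant1$ there is a fixed point $\varphi_n$ of $\kappa$ in $\cP$ such that~$\M(\tau_{\varphi_n})=3^n$.
\end{prop}

\begin{proof}
Take the neighbourhood $S^2\times D^2$ from Proposition~\ref{prop:knots}. Its point $(0,0)$ lies on the fixed sphere of~$r$. By the equivariant disc theorem, we may apply an equivariant diffeomorphism of~$S^4$, possibly orientation reversing, and assume that this point is $\infty$ and that $(w,z)=y$ near it. Then $\CP^2$ contains the complex blow-up of $S^2\times D^2$ at~$(0,0)$. This blow-up is the surface
\[
Q=\{([w_0:w_1],[v_0:v_1],z)\in\CP^1\times\CP^1\times D^2\mid w_1v_1=z\,w_0v_0\}.
\]
In the affine coordinates $w=w_1/w_0$ and $v=v_1/v_0$, the equation is $wv=z$, and $r$ acts by $(w,v,z)\mapsto(-w,-v,z)$.

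The description is symmetric in $w$ and~$v$. So the projection to $(v,z)$ also exhibits $Q$ as the blow-up of $S^2\times D^2$ at~$(0,0)$. The pre-image of a small ball about that point provides an $r$-equivariant embedding $\varphi_n$ of $\nu$ into~$\CP^2$. It preserves orientations, since it is holomorphic as a map of blow-ups. The sphere $\varphi_n(\ell)$ has square one and hence generates the homology. After composing with the complex conjugation of~$\nu$ if necessary, it lies in~$\cL$.

The manifold $\Sigma_{\varphi_n}$ is obtained from $S^4$ by replacing the copy of $S^2\times D^2$ with coordinates $(w,z)$ by the one with coordinates~$(v,z)$. If $w'=1/v$, the gluing is $w=zw'$, which is~$\gamma$. Proposition~\ref{prop:knots} now gives the degree.
\end{proof}

\section{Cohomology}

Let $Y$ be a CW-approximation of the Borel construction $(E\Z/2\times\cP)/(\Z/2)$ for the involution~$\kappa$. We show that the Miyazawa degrees of all fixed points are governed by one K-theory class on~$Y$, and that this is incompatible with finiteness of the cohomology of~$\cL$.

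We use complex K-theory with 2-adic coefficients. For finite complexes these groups are finitely generated $\Z_2$-modules, and in particular compact. Higher derived limits therefore vanish, and
\[
R=\K^0(Y;\Z_2)
\]
is the inverse limit over the finite subcomplexes of~$Y$. It is a commutative $\Z_2$-algebra whose underlying module is profinite.

\subsection{A class in K-theory}

A fixed point $\varphi$ of $\kappa$ gives a map $B\Z/2\to Y$. By the completion theorem~\cite{AtiyahSegal}, the ring $\K^0(B\Z/2;\Z_2)$ is the tensor product of the complex representation ring of $\Z/2$ with~$\Z_2$. Evaluating characters at the generator, we obtain a homomorphism of $\Z_2$-algebras
\[
\chi_\varphi\colon R\longrightarrow\Z_2.
\]

\begin{prop}\label{prop:class}
There is an element $\alpha$ of $R$ such that $\chi_\varphi(\alpha)=\M(\tau_\varphi)^2$ for every fixed point $\varphi$ of~$\kappa$.
\end{prop}

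\begin{proof}
The fibres of $Z\to\cP$ are 3-connected. Hence the vertical tangent bundle has a unique spin structure which extends the one defined by the framing along the section. Choose a lift of $r$ to~$\Spin(4)$. Its square is~$-1$. It extends uniquely to a lift of the involution of $Z$ to the spin structure, and the square of this lift is again~$-1$. Composition with $j$ gives an involution~$I$ of the fibrewise spinors. We let $I$ act on forms by the negative of the geometric action.

Consider a map from a finite complex $T$ to~$Y$. It determines a double cover $\widetilde T$ and an equivariant map~$\widetilde T\to\cP$. Pull $Z$ back along this map and choose an invariant fibrewise metric. The family of monopole maps over $\widetilde T$ commutes with~$I$, and so it descends to a map of real Hilbert bundles over~$T$. Finite-dimensional approximation~\cite{BauerFuruta,Szymik:Families} gives a fibrewise map
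\[
f_T\colon S^U\longrightarrow S^V,
\]
where $U$ and $V$ are real vector bundles of the same rank. Its stable class is independent of the choices and natural in~$T$.

The fibrewise smash product $f_T\wedge f_T$ is a map between the compactifications of the complex bundles $U\otimes\C$ and~$V\otimes\C$. If $t_U$ and $t_V$ denote their K-theory Thom classes, the equation
\[
(f_T\wedge f_T)^*t_V=\alpha_T\cdot t_U
\]
defines an element $\alpha_T$ of~$\K^0(T)$. It is not affected by homotopy or stabilisation of~$f_T$. So the $\alpha_T$ are natural in~$T$, and they define an element $\alpha$ of~$R$.

Let $\varphi$ be a fixed point. Over the skeleta of~$B\Z/2$, the family is associated with the $\langle I\rangle$-equivariant monopole map of~$\Sigma_\varphi$. The restriction of $\alpha$ is therefore the image of the virtual representation $\beta$ defined by $(f\wedge f)^*t_V=\beta\cdot t_U$ in equivariant K-theory, with $f$ as in~\eqref{eq:f}. Let $a$ and $b$ be the dimensions of the $(-1)$-eigenspaces of $I$ in $U$ and~$V$. Restrict this equation to the fixed spheres and evaluate characters at~$I$, as in tom Dieck's character formula~\cite{tomDieck,Bryan}. The result is
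\[
\deg(f^I)^2\cdot2^{b}=\beta(I)\cdot2^{a}.
\]
We have seen in Section~\ref{sec:invariants} that $a=b$. Hence $\beta(I)=\M(\tau_\varphi)^2$.
\end{proof}

\subsection{Finite generation}

The next result is a K-theoretic counterpart of the Smith inequality. Its proof applies to any space with an involution.

\begin{prop}\label{prop:finite}
If $\H^*(\cP;\F_2)$ is finite-dimensional, then $R$ is a finitely generated $\Z_2$-module.
\end{prop}

\begin{proof}
Let $L$ be the complex line bundle on $Y$ which comes from the sign representation, and let $S$ be its circle bundle. The space $S$ is weakly equivalent to $(\cP\times S^1)/(\Z/2)$, which fibres over a circle with fibre~$\cP$. By the Wang sequence, $\H^*(S;\F_2)$ is finite-dimensional.

The groups $\H^p(S;\Z_2)$ are profinite $\Z_2$-modules, and their reductions mod~$2$ embed into~$\H^p(S;\F_2)$. By the topological Nakayama lemma, they are finitely generated, and almost all of them vanish. The Atiyah--Hirzebruch spectral sequence then shows that $\K^0(S;\Z_2)$ is finitely generated.

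Put $x=1-[L]$. The Gysin sequence embeds $R/xR$ into~$\K^0(S;\Z_2)$. Therefore $R/(2,x)$ is finite. Since $L^2$ is trivial, we have~$x^2=2x$. So $x$ has square zero in~$R/2R$, and $R/2R$ is finite as well. Another application of the Nakayama lemma finishes the proof.
\end{proof}

\subsection{The size of the space of lines}

\begin{thm}\label{thm:infinite}
The vector space $\H^*(\cL;\F_2)$ is infinite-dimensional. In particular, the space of smooth lines in $\CP^2$ is not weakly equivalent to a finite complex.
\end{thm}

\begin{proof}
Assume that it is finite-dimensional. The mod~2 cohomology of $\U(2)$ has dimension at most one in each degree. So the Serre spectral sequence of~\eqref{eq:fibration} has constant coefficients, and $\H^*(\cP;\F_2)$ is finite-dimensional too. By Proposition~\ref{prop:finite}, the class $\alpha$ of Proposition~\ref{prop:class} is a root of a monic polynomial with coefficients in~$\Z_2$. Apply the homomorphisms $\chi_{\varphi_n}$ for the fixed points from Proposition~\ref{prop:lines}. They show that $9^n$ is a root of this polynomial for every~$n\geqslant1$. This is impossible, because $\Z_2$ is an integral domain.
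\end{proof}

The involution $r$ is isotopic to the identity, so that $\kappa$ preserves every component of~$\cP$. The proof can therefore be run on one component at a time. It shows that any component of $\cL$ which contains $\varphi_n(\ell)$ for infinitely many $n$ has infinite-dimensional mod~2 cohomology. If there is no such component, these explicit spheres represent infinitely many isotopy classes. We do not know which of the two alternatives holds. Theorem~\ref{thm:loop} shows that the standard component differs from the dual plane in either case.

\end{document}
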